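\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\HF}{\mathbf{HF}^-}
\newcommand{\HFr}{HF_{\mathrm{red}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CPb}{\overline{\C P}{}^2}

\title[Fillings of unbounded topology]{The surface singularity links with strong symplectic fillings of unbounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
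We determine, in terms of the resolution graph, all normal surface singularities whose links have minimal strong symplectic fillings with unbounded second Betti number. They include every non-rational singularity whose link is a rational homology sphere, and every Gorenstein singularity which is neither simple nor simple elliptic. Each such link has minimal strong fillings with any prescribed finitely presented fundamental group and arbitrarily large $b_2^+$. It also has infinitely many simply connected ones which are homeomorphic but pairwise non-diffeomorphic. For all remaining links, the reduced Heegaard Floer homology vanishes and every strong filling has $b_2^+=0$.
\end{abstract}

\maketitle

\section{\large Introduction}

The link $M$ of a normal complex surface singularity carries a canonical contact structure $\xi$, which up to contactomorphism depends only on the oriented manifold $M$ \cite{CNP}. A \textit{strong filling} of $(M,\xi)$ is a compact connected symplectic $4$-manifold $(W,\omega)$ with oriented boundary $M$ such that $\omega$ has a primitive near $M$ restricting to a positive contact form for $\xi$. It is \textit{minimal} if it contains no symplectic sphere of square $-1$.

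The links of simple and simple elliptic singularities have only finitely many minimal strong fillings up to diffeomorphism, by the work of Ohta and Ono \cite{OO03,OO05}. Kasuya and Oba \cite{KO} recently showed that the opposite happens when the link is a quotient of $Sol^3$ or $\widetilde{SL}(2;\mathbb R)$ by a lattice: then $b_2^+$ takes infinitely many values on the fillings. They start from the Liouville structures of Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu} on the product of $M$ with an interval, which are built from left-invariant forms. A general link, however, is a graph manifold with no homogeneous geometry.

Our aim is to decide, for \emph{every} normal surface singularity, whether the minimal strong fillings of its link have unbounded topology. Take a good resolution, with exceptional divisor $E=\sum E_v$, dual graph $\Gamma$ and canonical class $K$, and consider the following condition.
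\begin{itemize}
\item[$(\star)$] \textit{Either $\Gamma$ is not a tree, or there is a nonzero effective integral cycle $D=\sum m_vE_v$ such that $(K+E+D)\cdot E_v\ge 0$ whenever $m_v>0$.}
\end{itemize}
Our main result, Theorem~\ref{main}, is a dichotomy. If $(\star)$ holds, then every finitely presented group is the fundamental group of minimal strong fillings of $(M,\xi)$ with arbitrarily large $b_2^+$, and there is an infinite exotic family of simply connected minimal strong fillings. If $(\star)$ fails, then all strong fillings have $b_2^+=0$, and the minimal ones have bounded Betti numbers. When $M$ is a rational homology sphere, $(\star)$ says exactly that the singularity is not rational. Among Gorenstein singularities, it fails only for the simple and simple elliptic ones. In particular, the conclusion of \cite{KO} holds for all isolated hypersurface singularities in $\C^3$ other than those treated by Ohta and Ono.

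The proof goes as follows. Assuming $(\star)$, we construct a negative contact structure transverse to a Reeb field of $\xi$. This turns $[0,1]\times M$ into a Liouville domain. As in \cite{KO}, we then cap off one boundary component and take symplectic sums inside the cap. If $(\star)$ fails, we show that $\HFr(M;\F_2)=0$. For this we adapt the plumbing arguments of Ozsv\'ath--Szab\'o \cite{OSplumb} and N\'emethi \cite{Nem05} to curves of positive genus.

Let us describe the closest earlier results besides \cite{KO}. Baykur, N\'emethi and Plamenevskaya \cite[Section~1]{BNP}, following a remark of Van Horn-Morris, observed that a taut foliation on a non-rational link yields arbitrarily large fillings, provided that $\xi$ is a perturbation of the foliation. They indicated how to check this proviso for Seifert manifolds over $S^2$ and left the general case open. They also obtained unbounded Stein fillings for a class of graphs with a vertex of genus greater than $2$. Earlier infinite families for particular links are due to Ohta--Ono \cite{OO08} and Akhmedov--Ozbagci \cite{AO}, the latter being exotic. Geiges and Zehmisch \cite{GZ} realized all finitely presented groups by fillings of unit cotangent bundles. For a single curve of genus $g$ and square $-b$, condition $(\star)$ reads $b\le 2g-2$, a threshold already found by Li and Mak \cite[Section~2.3]{LM}. The bounded side of the dichotomy was also known for rational singularities, because their links are L-spaces \cite{Nem05,OSgenus}. N\'emethi \cite{Nem17} proved that no other link is an L-space, and Theorem~\ref{main} extends his characterization to links with $b_1>0$.

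A bound on Betti numbers does not imply finiteness for general contact manifolds \cite{Baykur,Ozbagci}. We do not settle the following question, which was asked for rational singularities in \cite{BNP}.

\begin{question}
If $(\star)$ fails, can $(M,\xi)$ have infinitely many minimal strong fillings up to diffeomorphism?
\end{question}

Section~\ref{links} describes $(M,\xi)$ by plumbing and interprets $(\star)$. The Liouville domains are constructed in Section~\ref{Liouville}, and the vanishing theorem is proved in Section~\ref{Floer}. Section~\ref{section: main} contains the main theorem and its corollaries.

\section{\large Surface singularity links and plumbed $3$-manifolds}\label{links}

We call a resolution \textit{good} if $E$ has normal crossings, its components are smooth, and any two of them meet at most once. Let $g_v$ be the genus of $E_v$, let $b_v=-E_v^2$, and let $\delta_v$ be the valence of $v$. We write $w\sim v$ for adjacent vertices. The adjunction formula gives
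\begin{equation}\label{adj}
K\cdot E_v=b_v+2g_v-2,\qquad (K+E)\cdot E_v=2g_v-2+\delta_v .
\end{equation}
A cycle $D$ as in $(\star)$ will be called \textit{admissible}. For an effective cycle $Z$, let $Z_{\rm red}$ be the sum of the curves in its support. Then
\begin{equation}\label{red}
(K+Z)\cdot E_v\le \bigl(K+E+(Z-Z_{\rm red})\bigr)\cdot E_v\qquad (v\in\supp Z).
\end{equation}

\subsection{The plumbing}
Let $\Sigma_v$ be $E_v$ with an open disk removed around each of its $\delta_v$ intersection points with other curves. Let $M_v\to\Sigma_v$ be the restriction of the principal circle bundle of Euler number $-b_v$ over $E_v$, which we trivialize over the removed disks. The link is the union of the $M_v$ and of one \textit{neck}
$$Y_{vw}=[-3,3]\times T^2\ni(t,\theta_v,\theta_w)$$
for each edge. The end $t=-3$ is attached to $M_v$. There $\theta_v$ is the fiber coordinate, and $x=e^{-t+i\theta_w}$ is a complex coordinate on $E_v$ centered in the removed disk. The end $t=3$ is attached to $M_w$, with fiber coordinate $\theta_w$ and base coordinate $y=e^{t+i\theta_v}$. We orient $M_v$ by the fiber followed by the base, so that the neck is oriented by
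$$\vol=dt\wedge d\theta_v\wedge d\theta_w .$$
Formulas on a neck are understood to extend slightly beyond its ends. They therefore prescribe germs along $\partial M_v$, which we extend over $M_v$ by two standard facts.

\smallskip
\noindent(E1) Suppose that a connection form $A$ is given near $\partial M_v$, and restricts to $d\theta_v+h_w\,d\theta_w$ on the torus facing $w$, with $h_w$ constant. By Stokes' theorem, any extension has total curvature
$$\int_{\Sigma_v}dA=2\pi\Bigl(b_v-\sum_{w\sim v}h_w\Bigr).$$
Conversely, every $2$-form with this integral and the given germ is the curvature of an extension. So if this number and the given curvature are both positive (resp.\ negative), then $A$ extends to a connection form which is a positive (resp.\ negative) contact form.

\smallskip
\noindent(E2) Let $\mathcal L$ be a complex line bundle of degree $d$ over $E_v$. Smooth sections of its pullback to $M_v$ which have weight $m$ under the circle action are sections over $\Sigma_v$ of a line bundle on $E_v$ of degree $d+mb_v$. Suppose that such a section is given near the torus facing $w$ as $e^{im\theta_v}u_w(x)$, in a frame of $\mathcal L$ over the disk, where $u_w$ is nowhere zero and has winding number $k_w$. If
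$$n=d+mb_v-\sum_{w\sim v}k_w\ge0,$$
then the section extends over $M_v$ so as to vanish on exactly $n$ fibers. Near each of them we may take it to be $e^{im\theta}z$, where $z$ is a complex coordinate on the base and $\theta$ is a fiber coordinate.

\subsection{The canonical contact structure}
Fix a nonincreasing smooth function $p(t)$ with $p=1$ for $t\le-1$ and $p(t)+p(-t)=1$, and put $q=1-p$. Define a vector field $R$ on $M$ to be the generator of the circle action on each $M_v$, and
$$R=p\,\partial_{\theta_v}+q\,\partial_{\theta_w}\quad\text{on } Y_{vw}.$$
The next lemma is essentially contained in \cite{GS,PS}. We give a proof in our coordinates.

\begin{lemma}\label{model}
There is a positive contact form $\alpha$ on $M$ whose Reeb field is a positive multiple of $R$ and whose kernel is contactomorphic to $\xi$.
\end{lemma}

\begin{proof}
An open book on $M$ is \textit{horizontal} if its binding consists of positively oriented fibers of the $M_v$ and its pages are positively transverse to the other fibers. We use two results of \cite{CNP}, restated in \cite[Section~2]{PS}. First, there are positive integers $a_v$ such that all $r_v=b_va_v-\sum_{w\sim v}a_w$ are positive and $\xi$ is supported by a horizontal open book with $r_v$ binding components in $M_v$. Second, horizontal open books with the same positive numbers $r_v$ support contactomorphic contact structures.

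For a small $c>0$, define $\alpha=f_1\,d\theta_v+f_2\,d\theta_w$ on $Y_{vw}$ by
$$f_1(t)=a_v+c\int_{-3}^tq,\qquad f_2(t)=a_w+c\int_t^3p .$$
Then $\alpha\wedge d\alpha=c(pf_1+qf_2)\vol>0$, $\iota_Rd\alpha=0$ and $\alpha(R)>0$. Near $\partial M_v$, the form $\alpha/a_v$ is a connection form of positive curvature. The total curvature in (E1) tends to $2\pi r_v/a_v>0$ as $c\to0$. Hence $\alpha$ extends to a positive contact form on $M$ with Reeb direction $R$.

Put $F=e^{i(a_v\theta_v+a_w\theta_w)}$ on $Y_{vw}$. By (E2), $F$ extends over $M_v$ as a function of weight $a_v$ vanishing on $r_v$ fibers. Then $(F^{-1}(0),\arg F)$ is a horizontal open book. Its binding is positively tangent to $R$, and $d(\arg F)(R)>0$. It therefore supports $\ker\alpha$, and the lemma follows.
\end{proof}

\subsection{Singularities satisfying $(\star)$}
Taking $D=E_v$, we see that $(\star)$ holds as soon as $b_v\le 2g_v-2+\delta_v$ for one vertex. For two large classes of singularities, the condition has a classical meaning.

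\begin{lemma}\label{meaning}
\begin{enumerate}
\item If all $g_v$ are zero, then $(\star)$ holds if and only if the singularity is not rational.
\item A numerically Gorenstein singularity which is neither simple nor simple elliptic satisfies $(\star)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\chi(Z)=-Z\cdot(Z+K)/2$. By Artin's criterion \cite{Artin}, the singularity is rational if and only if $\chi(Z)\ge1$ for all integral cycles $Z>0$. A rational graph is a tree, so we may assume that $\Gamma$ is a tree.

Suppose that the singularity is not rational, and take a minimal $Z>0$ with $\chi(Z)\le0$. For a reduced cycle, $\chi$ counts the connected components, so $Z\neq Z_{\rm red}$. For $v\in\supp Z$, minimality gives
$$(K+Z)\cdot E_v=\chi(Z-E_v)-\chi(Z)-1\ge0 .$$
By \eqref{red}, the cycle $Z-Z_{\rm red}$ is admissible.

Conversely, let $D$ be admissible. Form $Z$ by adding to $D$ one copy of each curve which lies in or meets its support. Then $(K+Z)\cdot E_v=(K+E+D)\cdot E_v\ge0$ for $v\in\supp D$. Any other $v\in\supp Z$ has multiplicity $1$ and a neighbor of multiplicity at least $2$, so again $(K+Z)\cdot E_v\ge0$. Thus $\chi(Z)\le0$.

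(2) By assumption, $K+E$ is numerically equivalent to $D'-D$, where $D$ and $D'$ are effective integral cycles without common components. For $v\in\supp D$ we have $(K+E+D)\cdot E_v=D'\cdot E_v\ge0$. So $D$ is admissible unless it is zero. If $D=0$, the singularity is log canonical, and hence rational, simple elliptic or a cusp \cite[Section~4.1]{KM}. A numerically Gorenstein rational singularity is simple, and the graph of a cusp is not a tree.
\end{proof}

\section{\large Liouville domains associated with singularity links}\label{Liouville}

The following theorem replaces the homogeneous constructions of McDuff \cite{McDuff}, Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu}.

\begin{theorem}\label{domain}
If $(\star)$ holds, then $[0,1]\times M$ is a Liouville domain in such a way that the boundary component $\{1\}\times M$ is contactomorphic to $(M,\xi)$.
\end{theorem}

\begin{proof}
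Take $\alpha$ from Lemma~\ref{model}. Lemma~\ref{negative} below provides a $1$-form $\beta$ with $\beta\wedge d\beta<0$ and $\beta(R)>0$. The second inequality means that $\beta\wedge d\alpha>0$. For a constant $C>0$ and $s\in[0,1]$, set
$$\lambda=(1+s)\alpha-C(1-s)\beta .$$
Then
$$(d\lambda)^2=2\,ds\wedge\Bigl[(1+s)(\alpha+C\beta)\wedge d\alpha-C(1-s)(\alpha+C\beta)\wedge d\beta\Bigr].$$
The first term in the bracket is positive, and the second contributes nonnegatively once $C$ is large. So $d\lambda$ is symplectic. On $\{1\}\times M$ we have $\lambda=2\alpha$. On $\{0\}\times M$ we have $\lambda=\alpha-C\beta$, which is a negative contact form on $M$ for large $C$. Thus $\lambda\wedge d\lambda$ is positive on the whole oriented boundary, which means that the Liouville field points outward.
\end{proof}

\begin{lemma}\label{negative}
If $(\star)$ holds, there is a $1$-form $\beta$ on $M$ with $\beta\wedge d\beta<0$ and $\beta(R)>0$.
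\end{lemma}

\begin{proof}
If $\Gamma$ is not a tree, let $S=\emptyset$. Otherwise let $S$ be the support of an admissible cycle $D=\sum m_vE_v$. We shall take $\beta=\eta+\varepsilon\gamma$, where $\gamma(R)>0$ and $\eta(R)=0$. The form $\gamma$ will be negative contact away from the vertices of $S$, and $\eta$ will take care of those vertices.

\smallskip
\noindent\textit{Step 1: the form $\gamma$.}
We choose a neighbor $n(v)$ of every $v\notin S$. If $S\ne\emptyset$, let $n(v)$ be closer to $S$ than $v$ is. If $S=\emptyset$, fix an oriented circuit in $\Gamma$. Let $n(v)$ be the successor of $v$ when $v$ lies on the circuit, and a neighbor closer to the circuit otherwise. In both cases we never have $w=n(v)$ and $v=n(w)$ simultaneously.

Fix $N>\max b_v$. For $w\sim v$, put $h_{vw}=N$ if $v\notin S$ and $w=n(v)$, and $h_{vw}=1/(2N)$ otherwise. Then $h_{vw}h_{wv}<1$ for every edge. So on $Y_{vw}$ there is a function $h(t)>0$ with
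$$h'>0,\qquad h(-3)=h_{vw},\qquad h(3)=1/h_{wv}.$$
Choose $f(t)>0$ with $f=1$ for $t\le-1$ and $f=1/h$ for $t\ge1$, and put
$$\gamma=f\,(d\theta_v+h\,d\theta_w).$$
We have $\gamma(R)>0$ and $\gamma\wedge d\gamma=-f^2h'\vol<0$. Near each $\partial M_v$ this is a connection form of negative curvature. If $v\notin S$, then $b_v-\sum_{w\sim v}h_{vw}<0$. By (E1), $\gamma$ extends over such an $M_v$ as a connection form which is negative contact. The extension for $v\in S$ is chosen in the next step.

\smallskip
\noindent\textit{Step 2: the pieces $M_v$ with $v\in S$.}
Write $\psi=m_v\theta_v+m_w\theta_w$ on $Y_{vw}$. We look for a section $\varphi_v$ of weight $-m_v$ of the pullback of the canonical bundle of $E_v$, such that
\begin{equation}\label{germ}
\varphi_v=\pm e^{-i\psi}\,dx/x
\end{equation}
near the torus facing $w$. We take the sign $+$ if $w\notin S$, and opposite signs at the two ends of an edge inside $S$. In the frame $dx$, the winding number of \eqref{germ} is $-m_w-1$. Hence the number $n$ in (E2) is
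$$2g_v-2-m_vb_v+\sum_{w\sim v}(m_w+1)=(K+E+D)\cdot E_v ,$$
which is nonnegative because $D$ is admissible. Take $\varphi_v$ as in (E2), regard it as a complex $1$-form on $M_v$, and put $\eta=\operatorname{Re}\varphi_v$. Clearly $\eta(R)=0$. If $\varphi_v=e^{-im_v\theta}u(z)\,dz$ locally, with $z=z_1+iz_2$, then
\begin{equation}\label{vertex}
\eta\wedge d\eta=-m_v|u|^2\,d\theta\wedge dz_1\wedge dz_2 .
\end{equation}
Near a zero of $\varphi_v$ we have $u(z)=z$. We extend $\gamma$ over $M_v$ as any connection form which equals $d\theta-(z_1dz_2-z_2dz_1)$ near each of these zeros.

\smallskip
\noindent\textit{Step 3: the necks with $v,w\in S$.}
Name the ends so that the sign in \eqref{germ} is $+$ at $v$, and put
$$\eta=-\cos\psi\,dt+\sin\psi\,(p\,d\theta_w-q\,d\theta_v).$$
This equals $\operatorname{Re}(e^{-i\psi}dx/x)$ for $t\le-1$ and $-\operatorname{Re}(e^{-i\psi}dy/y)$ for $t\ge1$, so it matches Step~2. We have $\eta(R)=0$ and
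\begin{equation}\label{neck}
\eta\wedge d\eta=-\bigl(m_vp+m_wq+(pq'-qp')\sin^2\psi\bigr)\vol<0,
\end{equation}
since $pq'-qp'=-p'\ge0$.

\smallskip
\noindent\textit{Step 4: the necks with $v\in S$ and $w\notin S$.}
Here $\psi=m_v\theta_v$. Choose a smooth function $\rho(t)$ which is $1$ near $-3$, positive on $[-3,-1)$ and zero on $[-1,3]$, with $\rho'<0$ on $(-5/2,-1)$. Then choose a smooth function $\tau(t)$ which is $1$ near $-3$, positive on $[-3,-1)$, and equal to $-\rho'/(m_vh)$ on $[-2,3]$. Put
$$\eta=-\tau\cos\psi\,dt+\rho\sin\psi\,d\theta_w .$$
This matches Step~2. It is supported in $\{t\le-1\}$, where $R=\partial_{\theta_v}$ and $\gamma=d\theta_v+h\,d\theta_w$. Hence $\eta(R)=0$, $\eta\wedge d\gamma=0$, and
\begin{equation}\label{cut}
\eta\wedge d\eta=-m_v\rho\tau\,\vol,\qquad
\gamma\wedge d\eta=-(\rho'+m_vh\tau)\sin\psi\,\vol .
\end{equation}
On all remaining pieces of $M$ we put $\eta=0$.

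\smallskip
\noindent\textit{Step 5: the contact condition.}
The form $\beta=\eta+\varepsilon\gamma$ satisfies $\beta(R)>0$ for every $\varepsilon>0$, and
$$\beta\wedge d\beta=\eta\wedge d\eta+\varepsilon(\gamma\wedge d\eta+\eta\wedge d\gamma)+\varepsilon^2\gamma\wedge d\gamma .$$
On the pieces where we put $\eta=0$, this is negative by Step~1. On the part $\{t\ge-2\}$ of a neck in Step~4, the first term is nonpositive and the second vanishes by \eqref{cut}, while the third is negative.

Near a zero of $\varphi_v$, we have $\eta\wedge d\gamma=0$ and $d\varphi_v=-im_v\,d\theta\wedge\varphi_v$. Both $\gamma-d\theta$ and $\varphi_v$ are $O(|z|)$, so $\gamma\wedge d\eta=O(|z|^2)$. Therefore
$$\beta\wedge d\beta=\bigl(-m_v|z|^2+\varepsilon\,O(|z|^2)-2\varepsilon^2\bigr)\,d\theta\wedge dz_1\wedge dz_2 ,$$
which is negative on a fixed neighborhood of the zero for all small $\varepsilon$.

The rest of $M$ has compact closure, on which $\eta\wedge d\eta<0$ by \eqref{vertex}, \eqref{neck} and \eqref{cut}. So $\beta\wedge d\beta<0$ everywhere when $\varepsilon$ is small.
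\end{proof}

\begin{remark}
The form $\varphi_v$ imitates the contraction with $R$ of a meromorphic $2$-form having polar divisor $E+D$, and this is the origin of $(\star)$. Away from its zeros, $\operatorname{Re}\varphi_v$ is pulled back from the tautological form on $T^*\Sigma_v$, the form underlying McDuff's example. The usefulness of transverse Reeb fields is known from the work of Zung \cite{Zung} and Massoni \cite{Massoni} on taut foliations and contact pairs. What is new in Lemma~\ref{negative} is that the Reeb field belongs to the canonical contact structure.
\end{remark}

\section{\large Vanishing of reduced Floer homology}\label{Floer}

For the sake of induction, $\Gamma$ now denotes any negative definite forest with weights $(g_v,-b_v)$. We define $K$ and admissible cycles by \eqref{adj}. Let $P_\Gamma$ be the plumbing of disk bundles, with its components joined by boundary sum, and let $M_\Gamma=\partial P_\Gamma$.

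\begin{theorem}\label{vanishing}
If $\Gamma$ has no admissible cycle, then $\HFr(M_\Gamma;\F_2)=0$.
\end{theorem}

We write $\HF(Y)$ for the minus version of Heegaard Floer homology over $\F_2[[U]]$, summed over all spin$^c$ structures; see \cite[Section~2]{MO}. It is a finitely generated module whose torsion submodule is isomorphic to $\HFr(Y;\F_2)$.

Put $g=\sum g_v$. Since $\Gamma$ is a nondegenerate forest, $H_1(M_\Gamma)/\mathrm{Tors}\cong H_1(P_\Gamma)\cong\Z^{2g}$. So $\HF(M_\Gamma)$ is a module over $\A=\F_2[[U]]\otimes\Lambda^*\Z^{2g}$. We identify spin$^c$ structures on $P_\Gamma$ with characteristic vectors $k$, regarded as rational cycles. Let $\Theta_k\in\HF(M_\Gamma)$ be the image of $1\in\HF(S^3)$ under the map induced by $(P_\Gamma,k)$. Let $G_\Gamma$ be the $\A$-submodule generated by all the $\Theta_k$. We use the following results of Ozsv\'ath and Szab\'o.

\begin{itemize}
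\item[(F1)] Cobordism maps commute with the actions of classes in $H_1/\mathrm{Tors}$ which agree in the cobordism. The composite of two cobordism maps is the sum of the maps of all spin$^c$ structures on the union having the given restrictions. A blow-up on whose exceptional class $c_1$ takes the value $j$ multiplies the map by $U^{(j^2-1)/8}$ \cite[Section~3]{OSfour}.
\item[(F2)] A cobordism with $b_2^+>0$ induces zero on $HF^\infty$ \cite[Lemma~8.2]{OSfour}. So its image in $\HF$ is torsion.
\item[(F3)] The surgeries on a knot with framings $\infty$, $n$, $n+1$, in this cyclic order, form an exact triangle. Each map is the sum over all spin$^c$ structures on a $2$-handle cobordism, and each handle is attached along a $(-1)$-framed meridian of the preceding attaching circle \cite{OSprop}. For the completed version see \cite{MO}.
\item[(F4)] If $\pm k\cdot E_v\ge b_v+2g_v$, then $\Theta_k\in\A\,\Theta_{k\pm2E_v}$. This is the adjunction relation; see \cite[Theorem~3.1]{OSsymp} and the paragraph following it.
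\item[(F5)] If $\mathfrak t$ extends over $P_\Gamma$, then $\HF(M_\Gamma,\mathfrak t)$ has rank $2^{2g}$. Indeed, this holds for the torsion spin$^c$ structure on $\#^{2g}S^1\times S^2$, and a $2$-handle cobordism with $b_2^-=1$ induces isomorphisms on $HF^\infty$ between torsion spin$^c$ structures \cite[Section~9]{OSabs}.
\end{itemize}

We first treat very negative weights.

\begin{lemma}\label{large}
For each $g$ there is $B\ge1$ with the following property. If $\Gamma$ has total genus $g$ and $b_v-\delta_v\ge B$ for all $v$, then $\HF(M_\Gamma)$ is torsion-free and equals $G_\Gamma$.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma$ is a single vertex. Then $M_\Gamma$ is the $(-b_v)$-surgery on the Borromean knot in $\#^{2g}S^1\times S^2$. Only torsion spin$^c$ structures contribute, by the adjunction inequality, since $H_2(M_\Gamma)$ is spanned by tori. The knot complex has a model $C$ with zero differential \cite[Section~9]{OSknot}. For large $b_v$, the surgery formula (\cite[Section~4]{OSknot}, see also \cite{OSint}) identifies each torsion spin$^c$ summand of $\HF(M_\Gamma)$ with the completion of
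$$C\{i\le0\}+C\{j\le s\}\subset C$$
for some $s$. This module is torsion-free. Its two terms are the images of $\HF(\#^{2g}S^1\times S^2)$ under the $2$-handle cobordism in two spin$^c$ structures. The latter module is generated over $\A$ by its top class, which is the image of $1$ under the $1$-handles. So $\HF(M_\Gamma)=G_\Gamma$.

Choose $B$ so that this argument applies in all genera up to $g$. For forests without edges, the lemma follows from the K\"unneth formula \cite{OSprop} and its naturality under cobordisms \cite[Section~4]{OSabs}.

We proceed by induction on the number of edges. Given an edge $vw$, form $\Gamma_0$ by deleting it and decreasing $b_v$ and $b_w$ by $1$. Form $\Gamma_1$ by contracting it to a vertex of genus $g_v+g_w$ with $b=b_v+b_w-2$. The numbers $b-\delta$ are preserved by deletion and add under contraction. Hence the lemma holds for $\Gamma_0$ and $\Gamma_1$.

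In the standard handle diagram of $P_{\Gamma_0}$, let $c$ be an unknot encircling one strand of each of the attaching circles for $v$ and $w$, with linking numbers $1$ and $-1$. Let $\mu$ be a meridian of $c$, and $\mu'$ a meridian of $\mu$. We add these circles to the diagram one at a time.
\begin{itemize}
\item Adding $c$ as a dotted circle gives $P_{\Gamma_1}$, since cancelling it joins the two attaching circles by connected sum.
\item Adding $\mu$ with framing $-1$ gives $P_\Gamma$, since cancelling it against $c$ clasps the two circles and lowers both framings by $1$.
\item Adding $\mu'$ with framing $-1$ gives $P_{\Gamma_0}\#\CPb$. If primes denote the classes of $P_{\Gamma_0}$ and $e$ is the exceptional class, suitably oriented, then $E_v=E_v'+e$ and $E_w=E_w'-e$. The other classes are unchanged.
\end{itemize}
So the surgeries on $c$ with framings $\infty,0,1$ are $M_{\Gamma_0},M_{\Gamma_1},M_\Gamma$. Attaching a $0$-framed handle to $P_{\Gamma_0}$ along $c$ creates a class of square zero which pairs nontrivially with $E'_v$. Since $P_{\Gamma_0}$ is negative definite, the cobordism from $M_{\Gamma_0}$ to $M_{\Gamma_1}$ has $b_2^+=1$. Its map vanishes by (F2) and induction. Thus (F3) gives an exact sequence
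$$0\to\HF(M_{\Gamma_1})\xrightarrow{\ \phi_1\ }\HF(M_\Gamma)\xrightarrow{\ \phi_0\ }\HF(M_{\Gamma_0})\to0 .$$
In particular $\HF(M_\Gamma)$ is torsion-free. By (F1) and induction, the image of $\phi_1$ lies in $G_\Gamma$. Infinite sums cause no difficulty here, as submodules are closed in the $U$-adic topology.

It remains to prove that $\phi_0(G_\Gamma)=\HF(M_{\Gamma_0})$. Let $d$ be the class taking the value $2$ on $E'_v$, the value $-2$ on $E'_w$, and zero on the other curves. By (F1), only the two extensions of $k$ with value $\pm1$ on $e$ contribute to $\phi_0(\Theta_k)$ modulo $U$. Therefore
$$\phi_0(\Theta_k)\equiv\Theta_{k'}+\Theta_{k'+d}\pmod U$$
for a characteristic vector $k'$ of $\Gamma_0$, and every $k'$ occurs for some $k$. The degree of $\Theta_{k'+nd}$ is $(k'+nd)^2/4$ up to a constant, so it tends to $-\infty$. By finite generation, $\Theta_{k'+nd}$ is divisible by $U$ for large $n$. Telescoping, we find that every $\Theta_{k'}$ lies in $\phi_0(G_\Gamma)+U\,\HF(M_{\Gamma_0})$. These classes generate $\HF(M_{\Gamma_0})$ over $\A$, so Nakayama's lemma finishes the proof.
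\end{proof}

The absence of admissible cycles enters through the next lemma, a variant of Laufer's algorithm \cite{Laufer} as used in \cite{Nem05}. We count $0$ as a reduced cycle.

\begin{lemma}\label{reduce}
Suppose that $\Gamma$ has no admissible cycle. Let $\mathcal K\neq\emptyset$ be the set of characteristic vectors restricting to a given spin$^c$ structure on $M_\Gamma$. Then there is $k_0\in\mathcal K$ such that, for every $k\in\mathcal K$, we have $\Theta_k\in\A\,\Theta_{k_0+2Z}$ for some reduced effective cycle $Z$.
\end{lemma}

\begin{proof}
The set $\mathcal K$ is a coset of $2H_2(P_\Gamma)$, and we order it coefficientwise. Put
$$\mathcal S=\{k\in\mathcal K\mid k\cdot E_v\le K\cdot E_v\text{ for all }v\}.$$
By negative definiteness, there is an integral cycle with positive coefficients which pairs negatively with every $E_v$. Hence each $k\in\mathcal K$ lies below some $k^*\in\mathcal S$. Also by negative definiteness, all elements of $\mathcal S$ lie above $K$. Moreover, $\mathcal S$ is closed under coefficientwise minima, because $E_v\cdot E_w\ge0$ for $v\neq w$. So $\mathcal S$ has a least element $k_0$.

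If $k\notin\mathcal S$, then $k\cdot E_v\ge K\cdot E_v+2=b_v+2g_v$ for some $v$, and (F4) allows us to replace $k$ by $k+2E_v$. Since $(k^*-k)\cdot E_v<0$, the coefficient of $E_v$ in $k^*-k$ is positive, so $k+2E_v\le k^*$. This process therefore ends in $\mathcal S$. We may thus assume that $k=k_0+2Z$ with $Z\ge0$.

Suppose that $Z$ is not reduced. The cycle $Z-Z_{\rm red}$ is not admissible, so by \eqref{red} some $v$ in its support satisfies $(K+Z)\cdot E_v\le-1$. Then
$$k\cdot E_v\le K\cdot E_v+2Z\cdot E_v\le-K\cdot E_v-2=-(b_v+2g_v).$$
By (F4) we may replace $Z$ by $Z-E_v$. After finitely many steps $Z$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
We use induction on the number of vertices, starting from the empty forest, for which $M_\Gamma=S^3$. By \eqref{adj}, the absence of admissible cycles is preserved when we delete a vertex or increase some $b_v$.

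First we show that $\HF(M_\Gamma)=G_\Gamma$. Let $\Gamma^+$ be obtained by increasing one $b_v$ by $1$. The surgeries with framings $\infty,-b_v-1,-b_v$ on the attaching circle for $v$ are
$$Y=M_{\Gamma\setminus v}\,\#\,(\#^{2g_v}S^1\times S^2),\qquad M_{\Gamma^+},\qquad M_\Gamma .$$
The module $\HF(Y)$ is torsion-free by induction. The cobordism from $M_\Gamma$ to $Y$ is given by a $0$-framed meridian of the attaching circle, so it has $b_2^+=1$ as before. By (F2) and (F3), the map $\HF(M_{\Gamma^+})\to\HF(M_\Gamma)$ is onto. The union of $P_{\Gamma^+}$ with the cobordism inducing this map is $P_\Gamma\#\CPb$. Hence the map sends $G_{\Gamma^+}$ into $G_\Gamma$ by (F1), and our claim for $\Gamma^+$ implies the claim for $\Gamma$. Increasing each $b_v$ a sufficient number $n_v$ of times, we reach a forest $\Gamma'$ to which Lemma~\ref{large} applies. This proves the claim.

It follows that only the spin$^c$ structures $\mathfrak t$ which extend over $P_\Gamma$ contribute to $\HF(M_\Gamma)$. Fix one of them. By Lemma~\ref{reduce}, $\HF(M_\Gamma,\mathfrak t)$ is generated over $\A$ by the classes $\Theta_{k_0+2Z}$, where $Z=\sum z_vE_v$ with $z_v\in\{0,1\}$.

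Let $V$ be the composite of the above cobordisms from $M_{\Gamma'}$ to $M_\Gamma$. Then $P_{\Gamma'}\cup V$ is a blow-up of $P_\Gamma$ with exceptional classes $e_{v,i}$ $(1\le i\le n_v)$, and the curves of $\Gamma'$ have classes $E'_v=E_v-\sum_ie_{v,i}$. Consider the characteristic vectors
$$\tilde k_Z=k_0+\sum_{v,i}e_{v,i}+2\sum_vz_vE'_v=k_0+2Z+\sum_{v,i}(1-2z_v)e_{v,i}.$$
The first expression shows that they all restrict to the same spin$^c$ structure $\mathfrak u$ on $V$. In the second, every coefficient $1-2z_v$ is $\pm1$. Since $H^1(P_{\Gamma'})\to H^1(M_{\Gamma'})$ is onto, a spin$^c$ structure on $P_{\Gamma'}\cup V$ is determined by its restrictions to the two parts. So (F1) gives
$$F_{V,\mathfrak u}\bigl(\Theta_{\tilde k_Z|P_{\Gamma'}}\bigr)=\Theta_{k_0+2Z}.$$
Hence $F_{V,\mathfrak u}\colon\HF(M_{\Gamma'},\mathfrak u|_{M_{\Gamma'}})\to\HF(M_\Gamma,\mathfrak t)$ is onto. Its source is torsion-free by Lemma~\ref{large}, and both modules have the same rank by (F5). So it is an isomorphism, and $\HF(M_\Gamma,\mathfrak t)$ is torsion-free.
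\end{proof}

\section{\large Main Theorem}\label{section: main}

We need the following result of Etnyre, Min and Mukherjee \cite[Theorem~1.13]{EMM}. Every closed connected contact $3$-manifold has a simply connected strong symplectic cap containing a Gompf nucleus, whose regular fiber is symplectic and has simply connected complement. We call such a cap \textit{special}. A nucleus has $b_2^+=1$, and its fiber is a torus of square zero lying in a cusp neighborhood.

We begin with two lemmas about an arbitrary closed connected contact $3$-manifold $(M,\xi)$. The first combines known constructions; compare \cite{BNP,GZ,KO}, and see \cite{Yasui} for the genus argument.

\begin{lemma}\label{many}
Suppose that $(M,\xi)$ is the boundary component $\{1\}\times M$ of a Liouville domain $[0,1]\times M$.
\begin{enumerate}
\item For every finitely presented group $G$, there are minimal strong fillings of $(M,\xi)$ with fundamental group $G$ and arbitrarily large $b_2^+$.
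\item There are infinitely many simply connected minimal strong fillings of $(M,\xi)$ which are homeomorphic but pairwise non-diffeomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
Gluing a special cap to $\{0\}\times M$, we obtain a strong filling $W_0$ of $(M,\xi)$ diffeomorphic to the cap. Let $T\subset W_0$ be the symplectic fiber of the nucleus. Both $W_0$ and $W_0\setminus T$ are simply connected.

(1) By \cite[Theorem~4.1]{Gompf} and its proof, there is a closed symplectic $4$-manifold with fundamental group $G$ containing a symplectic torus of square zero whose fundamental group maps trivially to $G$. Take its symplectic sum with $W_0$ along $T$. Then sum with the elliptic surface $E(n)$ along a fiber and a parallel copy of $T$. This gives a strong filling $W$. The complement of a fiber in $E(n)$ is simply connected, so van Kampen's theorem gives $\pi_1(W)\cong G$.

By additivity, $\chi(W)+\sigma(W)$ equals $4n$ plus a constant. The nullity $b_2^0(W)$ of the intersection form is at most $b_1(M)$, so
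$$\chi(W)+\sigma(W)\le1+b_1(M)+2b_2^+(W).$$
Hence $b_2^+(W)\to\infty$ as $n\to\infty$. Blowing down to a minimal filling changes neither $\pi_1$ nor $b_2^+$.

(2) Let $W_j$ be obtained from $W_0$ by knot surgery along $T$ with the $(2,2j+1)$ torus knot. This knot is fibered, so $W_j$ is a strong filling \cite{FS}. It is simply connected and has the same $b_2$ and $b_2^+$ as $W_0$. We still write $T$ for a parallel copy of the torus. It pairs nontrivially with a class in $H_2(W_j)$, namely the union of a punctured section of the nucleus and a Seifert surface.

Close up the $W_j$ with one special cap of $(M,\xi)$. The resulting symplectic manifolds $X_j$ are simply connected and have $b_2^+\ge2$. We have $SW_{X_0}\ne0$ by \cite{Taubes}. The knot surgery formula \cite{FS} reads
$$SW_{X_j}=SW_{X_0}\cdot\Delta_j(\exp(2[T])),$$
where the Alexander polynomial $\Delta_j$ has span $2j$. So $X_j$ has two basic classes which differ by $n[T]$ with $n\ge4j$. Let $\Sigma\subset W_j$ be a connected embedded surface of positive square and positive genus, with $\Sigma\cdot T\ne0$. The adjunction inequalities for these two classes give
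\begin{equation}\label{genus}
4j\le 4g(\Sigma)-4 .
\end{equation}
Since $b_2^+(W_j)>0$, finitely many connected surfaces of positive square and positive genus span $H_2(W_j;\Q)$. Under an orientation-preserving diffeomorphism $W_j\to W_{j'}$, one of them must pair nontrivially with $T$. So \eqref{genus} bounds $j'$ in terms of $j$, and the $W_j$ represent infinitely many oriented diffeomorphism types.

Each $W_j$ is obtained from a minimal filling $W'_j$ by at most $b_2(W_0)$ blow-ups. Hence the $W'_j$ also represent infinitely many diffeomorphism types. They are simply connected and have bounded $b_2$. The nondegenerate parts of their intersection forms have determinant $\pm|\mathrm{Tors}\,H_1(M)|$, so only finitely many forms occur. By Boyer \cite{Boyer}, compact simply connected $4$-manifolds with a given connected boundary and a given intersection form fall into finitely many homeomorphism types. An infinite subfamily of the $W'_j$ is therefore as required.
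\end{proof}

The second lemma is the argument of Ozsv\'ath and Szab\'o for L-spaces \cite{OSgenus}. For strong fillings it also works when $b_1(M)>0$.

\begin{lemma}\label{definite}
If $\HFr(M;\F_2)=0$, then every strong filling $W$ of $(M,\xi)$ has $b_2^+(W)=0$.
\end{lemma}

\begin{proof}
Suppose that $b_2^+(W)>0$. Glue on a special cap $V$ to obtain a closed symplectic manifold $(X,\omega)$ with $b_2^+\ge2$ and canonical spin$^c$ structure $\mathfrak s_0$. Let $X_2\subset V$ be a tubular neighborhood of a connected surface of positive square, and let $X_1=X\setminus\operatorname{int}X_2$. The map $H^1(X_2)\to H^1(\partial X_2)$ is onto. So $\partial X_2$ is an admissible cut in the sense of \cite{OSfour}, and spin$^c$ structures glue uniquely along it.

Let $\mathcal T$ be the set of spin$^c$ structures on $X$ which agree with $\mathfrak s_0$ on $W$ and on $V$. For $\mathfrak s\in\mathcal T$, the invariant $\Phi_{X,\mathfrak s}(1)\in\F_2$ is obtained from $F^-_{X_1,\mathfrak s}(1)\in\HFr(\partial X_1)$ by a linear map which is independent of $\mathfrak s$. By (F1),
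$$\sum_{\mathfrak s\in\mathcal T}F^-_{X_1,\mathfrak s}(1)=F^-_{V\cap X_1,\mathfrak s_0}\bigl(F^-_{W,\mathfrak s_0}(1)\bigr).$$
The class $F^-_{W,\mathfrak s_0}(1)$ lies in $\HFr(M)$ by (F2), so it is zero. Thus $\sum_{\mathfrak s\in\mathcal T}\Phi_{X,\mathfrak s}(1)=0$.

On the other hand, the elements of $\mathcal T$ differ by classes dual to surfaces in $M$, where $\omega$ is exact. So $c_1(\mathfrak s)\cdot[\omega]$ is constant on $\mathcal T$. By \cite[Theorem~1.1]{OSsymp}, $\Phi_{X,\mathfrak s_0}(1)=1$, and $\Phi_{X,\mathfrak s}=0$ for every other $\mathfrak s$ with the same value of $c_1(\mathfrak s)\cdot[\omega]$. The sum is therefore $1$, a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $(M,\xi)$ be the link of a normal complex surface singularity with its canonical contact structure, and fix any good resolution. The following are equivalent.
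\begin{enumerate}
\item[(a)] Condition $(\star)$ holds.
\item[(b)] The product $[0,1]\times M$ is a Liouville domain with $(M,\xi)$ as the boundary component $\{1\}\times M$.
\item[(c)] For every finitely presented group $G$, there are minimal strong fillings of $(M,\xi)$ with fundamental group $G$ and arbitrarily large $b_2^+$.
\item[(d)] The Betti numbers of the minimal strong fillings of $(M,\xi)$ are unbounded.
\item[(e)] Some strong filling of $(M,\xi)$ has $b_2^+>0$.
\item[(f)] $\HFr(M;\F_2)\ne0$.
\end{enumerate}
When these conditions hold, $(M,\xi)$ also has infinitely many simply connected minimal strong fillings which are homeomorphic but pairwise non-diffeomorphic.
\end{theorem}

\begin{proof}
Theorem~\ref{domain} gives (a)$\Rightarrow$(b). Lemma~\ref{many} gives (b)$\Rightarrow$(c) and the last assertion. The implication (c)$\Rightarrow$(d) is clear.

For (d)$\Rightarrow$(e), we use the theorem of Li and Mak \cite[Theorem~1.3]{LM} that $2\chi+3\sigma$ is bounded below on the minimal strong fillings of a fixed contact $3$-manifold. If (e) fails, every such filling satisfies
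$$2\chi+3\sigma=2+2b_2^0-2b_1-2b_3-b_2^-,\qquad b_2^0\le b_1(M).$$
So all Betti numbers are bounded.

Lemma~\ref{definite} gives (e)$\Rightarrow$(f). Finally, if $(\star)$ fails, then $\Gamma$ is a tree with no admissible cycle, so Theorem~\ref{vanishing} gives (f)$\Rightarrow$(a).
\end{proof}

Since blowing up preserves $b_2^+$, condition (c) provides, for each $G$, infinitely many fillings no two of which are related by blow-ups and blow-downs. Combining the theorem with Lemma~\ref{meaning} and the finiteness results of \cite{OO03,OO05}, we obtain two corollaries. The first contains the main theorem of \cite{KO}, because the links considered there are those of cusps and of hyperbolic Gorenstein quasihomogeneous singularities.

\begin{cor}
The link of a numerically Gorenstein normal surface singularity has infinitely many diffeomorphism types of minimal strong fillings exactly when the singularity is neither simple nor simple elliptic, and then all the conditions of Theorem~\ref{main} hold. This covers every isolated hypersurface singularity in $\C^3$ other than $A_n$, $D_n$, $E_6$, $E_7$, $E_8$, $\tilde E_6$, $\tilde E_7$ and $\tilde E_8$.
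\end{cor}

\begin{cor}
Suppose that all exceptional curves have genus zero, as is the case when the link is a rational homology sphere. Then the singularity is rational if and only if the minimal strong fillings of its link have bounded Betti numbers. If it is not rational, these fillings realize every finitely presented group with arbitrarily large $b_2^+$, and they include an infinite exotic family.
\end{cor}

\end{document}
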